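# Springer's theorem for involutions: a negative answer to the question of Parimala, Sridharan and Suresh

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parimala, Sridharan and Suresh asked in 2001 whether an anisotropic involution on a central simple algebra $A$ stays anisotropic over every field extension of degree prime to $2\operatorname{ind}A$. We show that the answer is no. We give an explicit unitary counterexample over $\mathbb Q(t)$, and counterexamples in every index that is not a power of $2$. The corresponding statement also fails for groups of type $E_8$.

We also prove that the answer is yes for unitary involutions of index $2$, and for involutions of any type and index over cubic and dihedral extensions. Consequently our explicit example has the smallest possible index, coindex and extension degree.

## 1. Introduction

All fields have characteristic different from $2$. Let $(A,\sigma)$ be a central simple algebra with involution, and let $F$ be the subfield of its centre fixed by $\sigma$. Write $A=M_n(D)$, where $D$ is a division algebra of degree $d$. We call $d$ the *index* and $n$ the *coindex* of $A$.

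Springer's theorem says that an anisotropic quadratic form stays anisotropic over every extension of odd degree. The lack of an analogue for involutions limits what motivic methods can say about them. For example, De Clercq, Quéguiner-Mathieu and Zhykhovich [DQZ] characterize motivic equivalence by means of $i_{w,2}(\sigma)$, the largest Witt index that $\sigma$ attains over extensions of odd degree. They leave open its comparison with the Witt index $i_w(\sigma)$ itself.

For unitary involutions, odd degree is too weak a hypothesis, since an extension of odd degree can lower the index. Parimala, Sridharan and Suresh [PSS] gave an example showing this and proposed the following formulation. It is question (i′) of the survey [BQ].

> **Question.** Let $\sigma$ be anisotropic, and let $L/F$ be a field extension of degree prime to $2d$. Is $\sigma_L$ anisotropic?

### Previous results

The answer was known to be yes in the following cases.

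- For $d=1$, and for symplectic involutions with $d=2$, by Springer's theorem.
- For $n\le 2$, by a theorem of Bayer-Fluckiger and Lenstra [BL].
- For orthogonal involutions with $d=2$, by [PSS].
- For totally decomposable involutions, and in some low degrees including orthogonal involutions of degree $12$; see Black and Quéguiner-Mathieu [BQ].
- For Galois extensions $L/F$, by Nokhodkar [N2]. That paper, from November 2026, records the general question as open.

When $d$ is a power of $2$, theorems of Karpenko, Tignol and Karpenko–Zhykhovich [Ka, KZ] make the Question equivalent to anisotropy over a generic index reduction field. Parimala [P] constructed projective homogeneous varieties with a zero-cycle of degree one and no rational point.

### New results

**Theorem A.** *Let $F=\mathbb Q(t)$, and let $\omega$ be a primitive cube root of unity. Let $D$ be the $F(\omega)$-algebra generated by $u,v$ with*
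$$u^3=2,\qquad v^3=t,\qquad vu=\omega uv,$$
*and let $*$ be the unitary involution with $\omega^*=\omega^{-1}$, $u^*=u$, $v^*=v$. Then $D$ is a division algebra, and the hermitian form $h=\langle1,1,1\rangle$ over $(D,*)$ is anisotropic. For every $m\ge2$, the form $h$ becomes isotropic over an extension of degree $m$. For $m=5$ one can take*
$$L=\mathbb Q(s),\qquad t=\frac{s^3(s^2+27)}{s^2+3}.$$
*In particular, the Question has a negative answer.*

**Theorem B.** *Let $d$ have an odd prime factor $\ell$, let $n\ge3$, and let $m\ge\ell$ be odd. Every field has a finitely generated extension $F$ over which there is an anisotropic unitary involution, on an algebra of index $d$ and coindex $n$, that becomes isotropic over a separable extension of degree $m$.*

**Theorem C.** *An anisotropic unitary involution on an algebra of index $2$ stays anisotropic over every extension of odd degree.*

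**Theorem D.** *Let $\sigma$ be an anisotropic involution of any type on an algebra of index $d$, and let $m=[L:F]$ be prime to $2d$. Then $\sigma_L$ is anisotropic in each of the following cases:*

1. *$L/F$ is separable, and its Galois closure has dihedral group of order $2m$;*
2. *$m=3$;*
3. *$d$ is a power of $2$, $L/F$ is separable, and the degree of its Galois closure is not divisible by $4$.*

The condition on $d$ in (3) is automatic for orthogonal and symplectic involutions. Together with the known cases, these theorems give the following.

**Corollary E.**

1. *Suppose that $d$ is not one of $4,8,16,\dots$. The Question has a positive answer for all unitary involutions of index $d$ and coindex $n$ if and only if $d\le2$ or $n\le2$.*
2. *Every counterexample, of any type, has $d\ge3$, $n\ge3$ and $[L:F]\ge5$. Theorem A attains all three bounds.*

More generally, one can ask whether the Tits index of a simple group is preserved by extensions of degree prime to its torsion primes; see [ABGV, Problem 7.3] and the introduction of [BQ]. This fails even in inner type, as the case $m=7$ of the next theorem shows.

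**Theorem F.** *For every $m\ge2$ there is an anisotropic group of type $E_8$, over a finitely generated extension of $\mathbb C$, that becomes isotropic over an extension of degree $m$.*

We do not settle the Question for index $2^r\ge4$ and arbitrary extensions of odd degree. In particular, its restriction to orthogonal and symplectic involutions remains open in general. Theorem D is our contribution to that case.

## 2. Conventions and quoted results

We discard split symplectic involutions, which are hyperbolic. Every other involution is adjoint to a nondegenerate hermitian form $h$ on a right vector space $V$ of dimension $n$ over a division algebra with involution $(D,*)$; see [KMRT, §4]. Our convention is $h(vx,wy)=x^*h(v,w)y$. We write $K$ for the centre of $D$ and $\mathbb H$ for the hyperbolic plane.

For any extension $L/F$, the involution $\sigma_L$ is isotropic if and only if $h_L(v,v)=0$ for some nonzero $v\in V\otimes_FL$. If $[L:F]$ is prime to $2d$, then $D_L$ is a division algebra.

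Let $X(h)$ be the smooth projective $F$-variety of totally isotropic submodules of $V$ of reduced dimension $d$. In the unitary case with $n\ge3$, it is a twisted form of the variety of flags of type $(d,nd-d)$ in a space of dimension $nd$. It is therefore geometrically integral.

We use Witt cancellation and the following facts.

**(2.1)** [BL, Cor. 1.4]. Hermitian forms over $(D,*)$ that become isometric over an extension of odd degree are isometric.

**(2.2)** [PSS, Thm. 3.5]. An anisotropic skew-hermitian form over a quaternion division algebra with its canonical involution stays anisotropic over every extension of odd degree.

**(2.3)** Under the extension $F((t))/F$, division algebras remain division algebras, anisotropic hermitian forms remain anisotropic, and projective varieties without rational points acquire none. This is seen by taking terms of lowest order in $t$.

## 3. The explicit counterexample

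This section proves Theorem A and uses no quoted results.

### Anisotropy

Identify $M=\mathbb Q(\omega,u)$ with a subfield of $\mathbb C$ by sending $u$ to the real cube root of $2$. Then $*$ acts on $M$ as complex conjugation. Let $\rho$ be the automorphism of $M$ that fixes $\omega$ and sends $u$ to $\omega u$.

The subring generated by $M$ and $v$ is the skew polynomial ring $M[v;\rho]$, which is a domain. Every element of $D$ can be moved into this subring by multiplying by a nonzero element of $\mathbb Q[t]$. Hence $D$ is a division algebra.

Suppose that $\sum x_i^*x_i=0$, with the $x_i$ not all zero. We may assume that $x_i\in M[v;\rho]$. Let $k$ be the largest of their degrees, and write $x_i=a_iv^k+(\text{lower terms})$ with $a_i\in M$. The term of degree $2k$ in $\sum x_i^*x_i$ is
$$v^k\Big(\sum|a_i|^2\Big)v^k\neq0.$$
This contradiction shows that $h$ is anisotropic.

### Isotropy

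Let $L=\mathbb Q(s)$ and $b=(s^2+27)/(s^2+3)$. For $g\in L^\times$, embed $F$ in $L$ by $t=bg^3$. We show that $h_L$ is isotropic.

The central element $z=(s+\sqrt{-3})/(s-\sqrt{-3})$ of $D_L$ satisfies
$$z^*=z^{-1},\qquad (z-2)(z^*-2)=5-\frac{4(s^2-3)}{s^2+3}=b.$$
Adjoin a central cube root $w$ of $z$, obtaining
$$B=D_L[w]/(w^3-z)=D_L\oplus D_Lw\oplus D_Lw^2.$$
Since $z^*=z^{-1}$, the involution extends to $B$ with $w^*=w^{-1}$.

Let $C$ be the commutative subring $L(\omega)[u,w]$, so that $B=C\oplus Cv\oplus Cv^2$. Conjugation by $v$ extends $\rho$ to $C$ and fixes $w$. For $a\in C$ we have $(av)^3=N(a)t$, where $N(a)=a\rho(a)\rho^2(a)$. Moreover,
$$N(w-u)=z-2,\qquad N\big((w-u)^*\big)=z^*-2 .$$
Thus $w-u$ is invertible. Put
$$a=(w-u)^{-1},\qquad y=g^{-1}a^*va=g^{-1}a^*\rho(a)\,v .$$
Then $y^*=y$ and $y^3=g^{-3}b^{-1}t=1$.

The element $e=1+\omega y+\omega^2y^2$ is nonzero, since its component in $C$ is $1$. It satisfies $ye=\omega^2e$, so
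$$e^*e=(1+\omega^2y+\omega y^2)e=(1+\omega+\omega^2)e=0.\tag{3.1}$$
Write $e=x_0+x_1w+x_2w^2$ with $x_i\in D_L$. Then $e^*e=\sum_{i,j}x_i^*x_jw^{j-i}$. Taking the component in $D_L$ gives
$$x_0^*x_0+x_1^*x_1+x_2^*x_2=0 .$$
Hence $h_L$ is isotropic.

The degree $[L:F]$ is the degree of the rational function $bg^3$. For $k\ge0$, the choice $g=s^k$ gives degree $3k+2$, and the choice $g=s^k/b$ gives degree $3k+4$. This covers every $m\ge2$ prime to $3$. The choice $g=s$ is the extension of degree $5$ in the statement.

If $3\mid m$, take $t=s^m$ and apply (3.1) to $y=s^{-m/3}v\in D_L$. ∎

## 4. Other indices, and type $E_8$

The next lemma turns points of several small degrees into one point whose degree is their sum. The sum can be prime to all the summands. We apply the lemma to anisotropic varieties with points of degrees $2$ and $\ell$, the phenomenon found by Parimala [P].

**Lemma 4.1.** *Let $X$ be a smooth, projective, geometrically integral variety over an infinite field $F_0$. Let $E_1,\dots,E_r$ be finite separable extensions of $F_0$, not necessarily distinct, with $X(E_i)\ne\emptyset$. Put $m=\sum[E_i:F_0]$. Then there exist:*

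- *a finitely generated extension $F/F_0$ that embeds over $F_0$ in some $F_0((t_1))\cdots((t_N))$;*
- *a separable field extension $L/F$ of degree $m$ with $X(L)\neq\emptyset$.*

*Proof.* Put $Y=X\times\mathbb A^1$. Choose primitive elements of the $E_i$ with pairwise distinct minimal polynomials, and pair them with points of $X(E_i)$. Taking all conjugates gives a Galois-stable set of $m$ distinct points of $Y$ over a separable closure.

Let $U\subset Y^m$ be the open set of tuples of distinct points. The symmetric group $S_m$ acts freely on $U$. The quotient $Z=U/S_m$ is smooth and geometrically integral, and our set of $m$ points defines an $F_0$-point of $Z$.

The completed local ring at this point is a power series ring over $F_0$. This gives the required embedding of $F=F_0(Z)$. The field $L=F_0(U/S_{m-1})$ is separable of degree $m$ over $F$. Projection to the last factor gives a point of $X(L)$. ∎

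### Proof of Theorem B

Let $\Gamma=\langle\rho,\iota\mid\rho^d=\iota^2=(\rho\iota)^2=1\rangle$. By letting $\Gamma$ permute variables, choose a Galois extension $M/k$ with group $\Gamma$, where $k$ is finitely generated over the given field.

Let $D$ be the ring of fractions of $M[v;\rho]$. It is a division algebra of degree $d$ with centre $M^{\langle\rho\rangle}(t)$, where $t=v^d$. Since $\rho\iota\rho=\iota$, it has an involution $*$ that fixes $v$ and acts on $M$ as $\iota$. This involution is unitary, with central fixed field $k(t)$.

Extend scalars to the rational function field $F_0=k(t,x_1,\dots,x_n)$, keep the name $D$, and put
$$h=\langle x_1,\dots,x_n\rangle .$$
This form is anisotropic. Indeed, for polynomials $y_i$ in $x_1,\dots,x_n$, the nonzero terms $x_iy_i^*y_i$ have leading monomials that are distinct modulo squares, so they cannot cancel.

The variety $X(h)$ has a point over the quadratic extension $F_0(\sqrt{-x_1x_2})$. We show that it also has a point over an extension of degree $\ell$. Put
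$$M'=M^{\langle\rho^\ell\rangle},\qquad k'=M^{\langle\rho^\ell,\iota\rangle},\qquad E=F_0\otimes_kk'.$$
Then $E/F_0$ is a separable field extension of degree $\ell$. The algebra $D_E$ contains
$$M'\otimes_kk'\;\cong\prod_{j\in\mathbb Z/\ell}M',\qquad x\otimes y\mapsto(\rho^j(x)y)_j .$$

Let $e_j$ be the corresponding idempotents. Conjugation by $v$ permutes them cyclically, so each $e_jD_E$ has reduced dimension $d/\ell$. The identity $\rho^j(\iota x)y=\iota(\rho^{-j}(x)y)$ shows that $e_j^*=e_{-j}$. Hence
$$e=e_1+\dots+e_{(\ell-1)/2}$$
satisfies $e^*e=0$, and the submodule $(eD_E)^n$ is totally isotropic for $h_E$.

This submodule is a direct sum of $n(\ell-1)/2$ submodules of reduced dimension $d/\ell$. Since $n\ge3$ and $\ell\ge3$, we have $n(\ell-1)/2\ge\ell$. The sum of any $\ell$ of these submodules is a point of $X(h)(E)$.

Write $m=\ell+2+\dots+2$ and apply Lemma 4.1. By (2.3), $D_F$ is a division algebra and $h_F$ is anisotropic. The form $h_L$ is isotropic. ∎

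### Proof of Theorem F

Let $G_0$ be the complex group of type $E_8$. We use one of the commuting triples of Borel, Friedman and Morgan [BFM].

The trivalent vertex of the extended Dynkin diagram determines an element $z$ of order $6$, with centralizer
$$H=(\mathrm{SL}_2\times\mathrm{SL}_3\times\mathrm{SL}_6)/\langle(\zeta_2,\zeta_3,\zeta_6)\rangle .$$
Each $\zeta_r$ generates the centre of $\mathrm{SL}_r$, because the deleted vertex is joined to an end of each of the three remaining chains.

Choose elements $x_r,y_r\in\mathrm{SL}_r(\mathbb C)$ of finite order with commutator $\zeta_r$, namely scalar multiples of a diagonal matrix and a cyclic permutation matrix. They generate $M_r(\mathbb C)$ as an algebra. The images $x,y\in H$ of $(x_2,x_3,x_6)$ and $(y_2,y_3,y_6)$ commute, and
$$\operatorname{Lie}(G_0)^{\langle x,y,z\rangle}=\operatorname{Lie}(H)^{\langle x,y\rangle}=0.\tag{4.1}$$

Let $N$ be a common multiple of the orders of $x,y,z$. Put
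$$F_0=\mathbb C(a,b,c),\qquad M=F_0(a^{1/N},b^{1/N},c^{1/N}).$$
Map the standard generators of $\Delta=\operatorname{Gal}(M/F_0)$ to $x,y,z$. Let $G$ be the resulting twisted form of $G_0$ over $F_0$.

The group $G$ is anisotropic, by the usual fixed point argument (compare [RY, Appendix]). If it were isotropic, then $G_0/P$ would have a $\Delta$-equivariant $M$-point for some proper parabolic subgroup $P$. Since $G_0/P$ is proper, we can specialize $a^{1/N},b^{1/N},c^{1/N}$ successively to zero, and we obtain a point fixed by $x,y,z$. The finite group $\langle x,y,z\rangle$ would then lie in a proper parabolic subgroup, and hence in one of its Levi subgroups. It would centralize a nontrivial torus, contradicting (4.1).

Let $X$ be the closed $G$-orbit in $\mathbb P(\operatorname{Lie}G)$. Its geometric points are the lines spanned by root vectors.

For $r=2,3$, the twisted form of $\mathfrak{sl}_r$ inside $\operatorname{Lie}G$ consists of the trace zero elements of a symbol algebra $(a,b)$ of degree $r$. This algebra splits over $F_0(a^{1/r})$. A nilpotent matrix of rank one in it is geometrically a root vector of $G$. Thus $X$ has points over extensions of degrees $2$ and $3$.

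Write $m$ as a sum of twos and threes, and apply Lemma 4.1. The group $G_F$ is anisotropic by (2.3). The group $G_L$ is isotropic because $X(L)\ne\emptyset$. ∎

## 5. Unitary involutions of index two

Let $D$ be a quaternion division algebra over $K=F(\kappa)$, with a unitary involution satisfying $\kappa^*=-\kappa$. By Albert's theorem [KMRT, (2.22)], we have $D=Q\oplus\kappa Q$ for a quaternion $F$-algebra $Q$ on which $*$ is the canonical involution.

We first produce a solution of a weaker equation over $F(t)$, and then lower its degree. This pattern comes from the Amer–Brumer theorem and Rost's argument [R]. Nokhodkar [N1] uses it for quaternion algebras with involution of the first kind. The new ingredient is the transformation in Lemma 5.2.

**Lemma 5.1.** *Suppose that $h$ becomes isotropic over an extension of odd degree. For every nonzero $c\in D$ with $c^*=c$, there is a nonzero $v\in V$ with $h(v,v)\in Fc$.*

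*Proof.* The form $c^{-1}h$ is hermitian for the unitary involution $x\mapsto c^{-1}x^*c$. We may therefore assume that $c=1$.

Write $h=h_0+\kappa h_1$, with $h_0$ and $h_1$ taking values in $Q$. On the $Q$-vector space $V$, the form $h_0$ is hermitian and $h_1$ is skew-hermitian. The form $h_1$ becomes isotropic over the given extension. By (2.2), there is $v\neq0$ with $h_1(v,v)=0$. Then $h(v,v)=h_0(v,v)\in F$. ∎

Let $x\mapsto\bar x$ be the $K$-linear canonical involution of $D$. Let $\iota$ be the automorphism of $D$ that fixes $Q$ and sends $\kappa$ to $-\kappa$. These maps commute, and $x^*=\iota(\bar x)$. Extend all three to $D[t]$, fixing $t$.

Choose a nonzero pure quaternion $i\in Q$, and put
$$\theta=\kappa i,\qquad c=t+\theta .$$
Then $c^*=c$ and $\bar cc=t^2-\theta^2\in F[t]$.

**Lemma 5.2.** *Let $u\in D[t]$ be monic of degree $k\ge1$. Suppose that the coefficient of $t^{2k-1}$ in $u^*u$ lies in $F+\theta$. Then there is a nonzero $u'\in D[t]$ of degree less than $k$ with*
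$$u'^*u'\equiv u^*u\pmod{F[t]\,c}.$$

*Proof.* Write the coefficient of $t^{k-1}$ in $u$ as $a=p+\kappa q$, with $p,q\in Q$. The hypothesis says that
$$a+a^*=(p+\bar p)+\kappa(q-\bar q)\in F+\theta .$$
Hence $q-\bar q=i$. Put $r=q+\bar q\in F$, and define
$$z=a-\iota(a)=\kappa r+\theta,\qquad x=t-\kappa r,\qquad g=xu-\iota(u)\,c .$$
The coefficient of $t^{k+1}$ in $g$ is zero. The coefficient of $t^k$ is $a-\kappa r-\iota(a)-\theta=0$. Thus $\deg g<k$.

Put $y=u^*u$ and $\nu=\bar uu\in K[t]$. We have
$$\iota(u)^*=\bar u,\qquad u^*\iota(u)=\nu^*,\qquad \bar u\,\iota(u)=\bar y .$$
Since $x$ is central, it follows that
$$g^*g=x^*x\,y-(x^*\nu^*+x\nu)\,c+c\bar yc .$$
The coefficient $x^*\nu^*+x\nu$ lies in $F[t]$. For the last term, use the identity
$$c\bar yc=(c\bar y+y\bar c)\,c-\bar cc\,y=\operatorname{Trd}(c\bar y)\,c-\bar cc\,y .$$
As $c$ and $y$ are symmetric, $\iota(c\bar y)=\bar cy$, which has the same reduced trace as $c\bar y$. Hence $\operatorname{Trd}(c\bar y)\in F[t]$. We conclude that
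$$g^*g\equiv\mu\,u^*u\pmod{F[t]\,c},\qquad\text{where}\quad\mu=x^*x-\bar cc=\theta^2-\kappa^2r^2=zz^* .$$
Since $\theta\notin K$, we have $z\ne0$, so $\mu\in F^\times$. The polynomial $u'=z^{-1}g$ satisfies $u'^*u'=\mu^{-1}g^*g$, which gives the required congruence.

It remains to check that $g\neq0$. If $g=0$, then $xu=\iota(u)c$. Taking reduced norms and then norms from $K(t)$ to $F(t)$ gives $(x^*x)^2=(\bar cc)^2$. Both $x^*x$ and $\bar cc$ are monic, so they are equal. This contradicts $\mu\ne0$. ∎

### Proof of Theorem C

Suppose that $h$ is anisotropic and becomes isotropic over an extension $L$ of odd degree. Apply Lemma 5.1 to $L(t)/F(t)$ and $c=t+\theta$, and clear denominators. We obtain a nonzero $v\in V[t]$ with
$$h(v,v)=\lambda\,(t+\theta),\qquad\lambda\in F[t].$$
Choose such a $v$ of minimal degree $k$, and let $v_k$ be its leading coefficient.

Since $h$ is anisotropic, the left side has degree $2k$ and leading coefficient $h(v_k,v_k)$. Therefore $k\ge1$, $\deg\lambda=2k-1$, and $h(v_k,v_k)\in F^\times$. After scaling $h$, we may assume that $h(v_k,v_k)=1$. Then $\lambda$ is monic.

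Put $u=h(v_k,v)$ and $w=v-v_ku$. The polynomial $u$ is monic of degree $k$. The vector $w$ is orthogonal to $v_k$ and has degree less than $k$. Thus
$$u^*u+h(w,w)=\lambda\,(t+\theta),\qquad\deg h(w,w)\le2k-2 .$$
Comparing coefficients of $t^{2k-1}$ shows that Lemma 5.2 applies to $u$.

The vector $v'=v_ku'+w$ is nonzero, since $h(v_k,v')=u'$. It has degree less than $k$, and $h(v',v')\in F[t]\,c$. This contradicts the minimality of $k$. ∎

## 6. Dihedral and cubic extensions

In this section the involution has any type and any index. The cyclic case of the next proposition is due to Nokhodkar [N2], who also argues by descending forms. We include it because our proof covers both cases at once.

**Proposition 6.1.** *Let $m\ge3$ be prime to $2d$. Let $M/F$ be Galois with group $\Gamma$, either cyclic of order $m$ or dihedral of order $2m$. Let $L$ be an intermediate field of degree $m$ over $F$. If $h_L$ is isotropic, then so is $h$.*

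*Proof.* Replacing $F$ by $F(t)$, we may assume that $F$ is infinite. Since $D_L$ is a division algebra, $h_L\cong\mathbb H\perp h'$ for some form $h'$. By (2.1), it suffices to find a form $h_0$ over $D$ with $(h_0)_L\cong h'$. We may assume that $h'$ has positive dimension.

Let $(W,g)=h'_M$. Let $G$ be its isometry group, an algebraic group over $M$, and let $\tau$ be the adjoint involution on $\operatorname{End}_{D_M}(W)$. For $\gamma\in\Gamma$, a *$\gamma$-isometry* is an additive bijection $f$ of $W$ such that
$$f(wx)=f(w)\gamma(x),\qquad g(fw,fw')=\gamma\big(g(w,w')\big)$$
for all $w,w'\in W$ and $x\in D_M$. Here $\gamma$ acts on $D_M=D\otimes_FM$ through the second factor.

**Step 1: a group of semilinear isometries with cyclic kernel.**

Suppose first that $\Gamma$ is dihedral. Let $s$ generate $\operatorname{Gal}(M/L)$, and choose a reflection $r$ with $\Gamma=\langle s,r\rangle$. The map $\phi=1\otimes s$ is an $s$-isometry with $\phi^2=1$.

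Since $m$ is odd, $r$ is conjugate to $s$. Hence $L'=M^{\langle r\rangle}$ is $F$-isomorphic to $L$, and $h_{L'}\cong\mathbb H\perp h''$ for some $h''$. Witt cancellation gives $h''_M\cong g$. Transporting $1\otimes r$ to $W$, we get an $r$-isometry $\psi$ with $\psi^2=1$. For $x\in G^0(M)$, put
$$\Pi_x=\langle\phi,\;x\psi x^{-1}\rangle,\qquad T_x=(\phi\,x\psi x^{-1})^m .$$

Suppose next that $\Gamma=\langle r\rangle$ is cyclic. The map $1\otimes r$ on $V_M$ carries $W$ onto the orthogonal complement of another hyperbolic plane. By Witt cancellation, $W$ therefore has an $r$-isometry $\psi$. For $x\in G^0(M)$, put
$$\Pi_x=\langle x\psi\rangle,\qquad T_x=(x\psi)^m .$$

In both cases the natural map $\Pi_x\to\Gamma$ is surjective, with kernel generated by $T_x$.

**Step 2: choosing $T_x$ with distinct eigenvalues.**

Moving all occurrences of $\phi$ and $\psi$ to the right gives
$$T_x=\Big(\prod_{\gamma\in\Gamma}(p_\gamma\,x\,p_\gamma^{-1})^{\pm1}\Big)\,T_1,$$
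with the factors in a suitable order. Here $p_\gamma$ is a $\gamma$-isometry independent of $x$, and each $\gamma$ occurs exactly once. In the dihedral case the $p_\gamma$ are the $2m$ nonempty initial subwords of $(\phi\psi)^m$. In the cyclic case they are $1,\psi,\dots,\psi^{m-1}$.

The Weil restriction $R=R_{M/F}(G^0)$ is connected and reductive, so $R(F)=G^0(M)$ is Zariski dense in $R$ [Bo, 18.3]. The $p_\gamma$ identify $R_M$ with $(G^0)^\Gamma$, and under this identification $x\in R(F)$ becomes $(p_\gamma xp_\gamma^{-1})_\gamma$. It follows that the elements $T_x$ are dense in the component $G^0T_1$.

Over an algebraic closure, $G$ is $\mathrm{GL}_N$, $\mathrm{Sp}_N$ or $\mathrm O_N$, where $N=(n-2)d$. Every component of each of these groups contains an element with $N$ distinct eigenvalues. We may therefore fix $x$ so that the reduced characteristic polynomial of $T=T_x$ is separable.

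Let $E=(K\otimes_FM)[T]$. This is a commutative étale algebra, and $W$ is a free $E$-module of rank $d$. Both assertions can be checked over an algebraic closure, where $W$ is a sum of $d$ copies of the standard module.

Since $\tau(T)=T^{-1}$, the algebra $E$ is stable under $\tau$. The group $\Pi_x$ normalizes $E$ and acts on it through $\Gamma$, commuting with $\tau$. Put $S=\{a\in E:\tau(a)a=1\}$, which contains $T$. We obtain an extension
$$1\longrightarrow S\longrightarrow S\,\Pi_x\longrightarrow\Gamma\longrightarrow1\tag{6.1}$$
with *abelian* kernel. Let $\xi\in H^2(\Gamma,S)$ be its class.

**Step 3: the extension splits.**

It splits over $\Gamma_0=\operatorname{Gal}(M/L)$, because either $\Gamma_0$ is trivial or $\phi$ gives a splitting. Since $[\Gamma:\Gamma_0]=m$, we get $m\xi=0$.

Choose lifts $f_\gamma$ of the elements of $\Gamma$, and write $f_\gamma f_\delta=\xi_{\gamma,\delta}f_{\gamma\delta}$. The lifts act semilinearly on $\Lambda_E^dW$, which is free of rank one. Let $\varepsilon$ be a generator, and write $f_\gamma\varepsilon=b_\gamma\varepsilon$ with $b_\gamma\in E^\times$. Then
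$$\xi_{\gamma,\delta}^{\,d}=b_\gamma\,\gamma(b_\delta)\,b_{\gamma\delta}^{-1}.$$
Apply the $\Gamma$-equivariant homomorphism $E^\times\to S$, $a\mapsto a\,\tau(a)^{-1}$, which restricts to squaring on $S$. This gives $2d\,\xi=0$. As $m$ is prime to $2d$, we conclude that $\xi=0$.

**Step 4: descent.**

Let $\gamma\mapsto f_\gamma$ now be a splitting of (6.1). In the dihedral case we adjust it so that $f_s=\phi$, as follows.

The element $\phi f_s^{-1}\in S$ defines a $1$-cocycle of $\Gamma_0$. Since $m$ is odd, $\Gamma_0\cap\gamma\Gamma_0\gamma^{-1}$ is trivial for $\gamma\notin\Gamma_0$. The double coset formula then shows that $\operatorname{res}\circ\operatorname{cor}$ is the identity on $H^1(\Gamma_0,S)$. Hence our cocycle extends to a cocycle $(a_\gamma)$ of $\Gamma$. Replace $f_\gamma$ by $a_\gamma f_\gamma$.

The $f_\gamma$ form a Galois descent datum on $(W,g)$. The form $g$ therefore restricts to a hermitian form $h_0$ on the $D$-space $W^\Gamma$. The space $W^\Gamma\otimes_FL=W^{\Gamma_0}$ is the underlying space of $h'$, so $(h_0)_L\cong h'$. ∎

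### Proof of Theorem D

Part (1) is contained in Proposition 6.1.

For (2), a separable cubic extension is cyclic or has Galois closure with group $S_3$, so Proposition 6.1 applies.

It remains to treat $L=F(\sqrt[3]a)$ in characteristic $3$. The ring $F[[t]][y]/(y^3-ty-a)$ is a complete discrete valuation ring with residue field $L$. Its fraction field $L'$ is a separable cubic extension of $F((t))$. If $h_L$ is isotropic, then $X(h)$ has an $L$-point, and by Hensel's lemma it has an $L'$-point. By the separable case, $h$ is isotropic over $F((t))$. By (2.3), it is isotropic over $F$.

For (3), let $M$ be the Galois closure of $L/F$, with group $\Gamma$. Since $m$ is odd, $\operatorname{Gal}(M/L)$ contains a Sylow $2$-subgroup $P$ of $\Gamma$. As $|P|\le2$, we have $\Gamma=N\rtimes P$ with $N$ of odd order. The group $N$ is solvable by the Feit–Thompson theorem.

For an odd prime $\ell$, every simple $\mathbb F_\ell[P]$-module is one-dimensional. So there is a chain of $P$-stable subgroups
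$$N=N_0\triangleright N_1\triangleright\dots\triangleright N_k=1$$
whose successive quotients have prime order, with $P$ acting on each by $\pm1$. Every extension $M^{N_{j+1}P}/M^{N_jP}$ has odd prime degree, and is cyclic or has dihedral Galois closure. Applying Proposition 6.1 at each step shows that $\sigma$ is anisotropic over $M^P$, which contains $L$. ∎

## 7. Consequences

*Proof of Corollary E.* Let $[L:F]$ be prime to $2d$, so that $D_L$ is a division algebra. If $n=1$, then $h_L$ is anisotropic. If $n=2$, an isotropic $h_L$ is hyperbolic, and (2.1) applies. If $d\le2$, the answer is positive by Springer's theorem, (2.2) and Theorem C.

If $n\ge3$ and $d$ has an odd prime factor, Theorem B with $m$ a large prime gives a counterexample. This proves (1). Part (2) follows from the positive cases above and Theorem D(2). ∎

Finally, Theorem C lets one replace $i_{w,2}$ by the Witt index itself in the results of [DQZ], for unitary involutions of index $2$.

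**Corollary 7.1.** *Let $\sigma$ and $\sigma'$ be $K/F$-unitary involutions on an algebra $A$ of index $2$ and degree at least $4$. Let $\mathcal F$ be the function field of the Weil transfer $R_{K/F}\operatorname{SB}(A)$ of the Severi–Brauer variety of $A$.*

1. *We have $i_w(\sigma_{\mathcal F})=i_w(\sigma)$. In particular, if $\sigma$ is anisotropic, then so is $\sigma_{\mathcal F}$.*
2. *The involutions $\sigma$ and $\sigma'$ are motivic equivalent in the sense of [DQZ] if and only if $i_w(\sigma_E)=i_w(\sigma'_E)$ for every field extension $E/F$.*

*Proof.* By [KZ], in the form given in [DQZ, Lemma 2.5], we have $i_w(\sigma_{\mathcal F})=i_{w,2}(\sigma)$. By [DQZ, §3.4], the involutions are motivic equivalent if and only if $i_{w,2}(\sigma_E)=i_{w,2}(\sigma'_E)$ for all $E$.

It therefore suffices to show that $i_{w,2}=i_w$ over every $E$. If $K\otimes_FE$ is not a field, both indices are maximal by definition. Otherwise, apply Theorem C, or Springer's theorem if $A_E$ is split, to the anisotropic part. ∎
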